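\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\Ave}{Ave}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\bE}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
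\newcommand{\cH}{\mathcal H}
\newcommand{\ot}{\mathbin{\overline\otimes}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}

\title[Noncommutative Khintchine Inequalities]{Sharp Noncommutative Khintchine Inequalities for Rademacher Sums and $q$-Araki--Woods Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the optimal constant in the noncommutative $L^1$ Khintchine inequality for Rademacher variables is $\sqrt2$.
This closes the gap between $\sqrt2$ and $\sqrt3$ left by Haagerup and Musat.
The same constant holds on the full first chaos of every thermal baby Fock model and of every $q$-Araki--Woods algebra with $-1<q<1$.
For an odd number of real Gaussian variables we find the exact constant, which increases to $\sqrt2$.
We deduce the exact cotype $2$ constant of noncommutative $L^1$ spaces and the sharp little Grothendieck inequality for real-linear maps on $C^*$-algebras.
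\end{abstract}

\maketitle

\section{Introduction}

The best constant in the classical $L^1$ Khintchine inequality was found by Szarek \cite{Sza}; its value is $\sqrt2$.
Haagerup \cite{Haa81} determined the best constants for the other exponents.
Lata{\l}a and Oleszkiewicz \cite{LO} showed that the constant $\sqrt2$ also compares the first two moments of a Rademacher sum in any Banach space.

In 1986, Lust-Piquard \cite{LP} proved Khintchine inequalities with coefficients in the Schatten classes for $1<p<\infty$.
In 1991, Lust-Piquard and Pisier \cite{LPP} reached $p=1$.
They showed that there is a universal constant $C$ such that
\begin{equation}\label{eq:intro}
 \inf_{x_i=a_i+b_i}\Bigl\{\Bigl\|\Bigl(\sum_i a_i^*a_i\Bigr)^{1/2}\Bigr\|_1+\Bigl\|\Bigl(\sum_i b_ib_i^*\Bigr)^{1/2}\Bigr\|_1\Bigr\}
 \le C\Ave_{\epsilon\in\{\pm1\}^n}\Bigl\|\sum_i\epsilon_ix_i\Bigr\|_1 .
\end{equation}
In 2001, Buchholz \cite{Buc} obtained optimal constants for even integers $p$, and in 2017, Pisier and Ricard \cite{PR} covered the range $0<p<1$.

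In 2007, Haagerup and Musat \cite{HM} proved that $\sqrt2$ is the best constant in \eqref{eq:intro} when the signs are replaced by complex Gaussian or Steinhaus variables.
They obtained the same constant in Junge's inequality \cite{Jun} for the annihilation operators of a CAR algebra with a quasi-free state.
For the signs themselves they proved $\sqrt2\le C\le\sqrt3$ and left the value open; see also the survey \cite{Pis12}.
Their argument rests on fourth moments, and the number $3$ is the fourth moment of a real Gaussian variable.
To our knowledge, $\sqrt3$ has remained the best upper bound.

In this paper, we prove \eqref{eq:intro} with $C=\sqrt2$ in the predual of every von Neumann algebra (Theorem~\ref{thm:main}).
We then carry the constant to thermal baby Fock models with arbitrary commutation signs (Theorem~\ref{thm:thermal}) and to $q$-Araki--Woods algebras (Theorem~\ref{thm:AW}).
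In these models creation and annihilation operators may occur together.
For $n$ real Gaussian variables we obtain a constant that is exact for every odd $n$ (Corollary~\ref{cor:gauss}).
All of these results concern $p=1$.
We do not determine the best constant for an even number of Gaussian variables, or for a fixed value of $q$.

Our argument resembles in outline the recent proof by Wu \cite{Wu} of sharp logarithmic Sobolev inequalities on $q$-Araki--Woods algebras, which builds on work of Biane \cite{Bia} and of Lee and Ricard \cite{LR}.
Wu compresses an operator to a simpler positive object by a map that preserves the $L^2$ norm.
This lets a one-site inequality tensorize over the baby Fock model, whatever its signs, and a central limit then leads to the $q$-Araki--Woods algebras.
We use a different compression.
The one in \cite{Wu} is King's \cite{King}, which replaces blocks by their norms and so forgets the coefficient algebra.
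We replace an operator by its modulus, as Gross \cite{Gro} did for the Clifford--Dirichlet form.
The use of the spectral gap on even functions comes from \cite{LO,KLO}.
These ingredients give an $L^2$ inequality, and the new step is a nearest-point argument that converts it into \eqref{eq:intro} with no loss in the constant.

Section 2 collects the row and column norms and the Fock models.
Section 3 proves the sharp inequality for Rademacher sums.
Section 4 treats the non-tracial models.
Section 5 treats spheres and Gaussian variables.
Section 6 contains the applications to cotype and to the little Grothendieck inequality.

\section{Preliminaries}

This section fixes the notation and records three auxiliary lemmas.

\subsection{Row and column norms}
Let $\cM$ be a von Neumann algebra.
We identify its predual with the Haagerup space $L^1(\cM)$, with trace functional $\tr$; see \cite{PX}.
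For $z=(z_1,\ldots,z_n)\in\cM^n$, put
\[
 \|z\|_{\rc}=\max\Bigl\{\Bigl\|\sum_iz_i^*z_i\Bigr\|^{1/2},\Bigl\|\sum_iz_iz_i^*\Bigr\|^{1/2}\Bigr\}.
\]
For $x\in L^1(\cM)^n$, let $\tn{x}$ denote the left side of \eqref{eq:intro}.
These norms are in duality:
\begin{equation}\label{eq:duality}
 \tn{x}=\sup\Bigl\{\Bigl|\sum_i\tr(z_i^*x_i)\Bigr|:\|z\|_{\rc}\le1\Bigr\}.
\end{equation}

By a \emph{tracial algebra} we mean a von Neumann algebra with a faithful normal tracial state.
Let $(\cN,\nu)$ be a tracial algebra, and let $\xi_1,\ldots,\xi_n\in\cN$ be orthonormal in $L^2(\cN)$.
Write $\bE=\id\otimes\nu:\cM\ot\cN\to\cM$.
The coefficients of $F\in\cM\ot\cN$ are
\begin{equation}\label{eq:coeff}
 \widehat F_i=\bE\bigl((1\otimes\xi_i^*)F\bigr)=\bE\bigl(F(1\otimes\xi_i^*)\bigr),
\end{equation}
where the two expressions agree because $\nu$ is a trace.
The map $F\mapsto\widehat F$ is weak-$^*$ continuous.
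Bessel's inequality, applied to $F$ and to $F^*$, gives $\|\widehat F\|_{\rc}\le\|F\|$.
We call $F$ a \emph{lift} of $z\in\cM^n$ if $\widehat F=z$.

For $x\in L^1(\cM)^n$, the norm of $\sum_ix_i\otimes\xi_i$ in $L^1(\cM\ot\cN)$ is
\begin{equation}\label{eq:L1}
 \Bigl\|\sum_ix_i\otimes\xi_i\Bigr\|_1=\sup\Bigl\{\Bigl|\sum_i\tr(\widehat F_i^{\,*}x_i)\Bigr|:\|F\|\le1\Bigr\}.
\end{equation}
If $\cN$ is commutative, this is the mean of $\|\sum_i\xi_i(\cdot)x_i\|_1$.

\begin{lemma}\label{lem:reduction}
Let $C>0$.
Suppose that for every tracial algebra $\cM$, each $z\in\cM^n$ has a lift of norm at most $C\|z\|_{\rc}$.
Then the same holds for every von Neumann algebra $\cM$, and
\[
 \Bigl\|\sum_ix_i\otimes\xi_i\Bigr\|_1\le\tn{x}\le C\Bigl\|\sum_ix_i\otimes\xi_i\Bigr\|_1,
 \qquad x\in L^1(\cM)^n.
\]
\end{lemma}
\begin{proof}
Let $\|z\|_{\rc}\le1$, and assume first that $\cM$ is $\sigma$-finite.
We use Haagerup's reduction theorem \cite[Section 2]{HJX}.
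It provides a von Neumann algebra $\cR\supseteq\cM$, a normal conditional expectation $\Phi:\cR\to\cM$, and normal conditional expectations $\Phi_k:\cR\to\cR_k$ onto tracial subalgebras, such that $\Phi_k(a)\to a$ weak-$^*$ for all $a\in\cR$.
The Schwarz inequality gives $\|(\Phi_k(z_i))_i\|_{\rc}\le1$.
Choose a lift $F_k\in\cR_k\ot\cN$ of this tuple with $\|F_k\|\le C$.
A weak-$^*$ cluster point $F$ of $(F_k)$ is a lift of $z$ in $\cR\ot\cN$, and $(\Phi\otimes\id)(F)$ is a lift in $\cM\ot\cN$.

In general, the $\sigma$-finite projections $e\in\cM$ increase to $1$.
Lift $(ez_ie)_i$ in $e\cM e\ot\cN$ and take a cluster point again.
The two inequalities now follow by comparing \eqref{eq:duality} with \eqref{eq:L1}.
\end{proof}

\begin{lemma}\label{lem:norming}
Let $(\cA,\tau)$ be a tracial algebra, and let $X,U\in\cA$ satisfy $\|U\|\le1$ and $\re\tau(X^*U)=\|X\|_1$.
Then $X^*U=|X|$ and $UX^*=|X^*|$.
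\end{lemma}
\begin{proof}
Let $X=W|X|$ be the polar decomposition.
Then
\[
 \bigl\|(U-W)|X|^{1/2}\bigr\|_2^2\le2\|X\|_1-2\re\tau(X^*U)=0.
\]
Hence $U|X|=X$, and $UX^*=U|X|W^*=XW^*=|X^*|$.
The pair $(X^*,U^*)$ satisfies the same hypotheses, so $U^*X=|X|$.
Take adjoints.
\end{proof}

\subsection{Baby Fock models and \texorpdfstring{$q$}{q}-Araki--Woods algebras}\label{sec:models}
Fix signs $\varepsilon_{ij}=\varepsilon_{ji}\in\{-1,1\}$ for $i\ne j$.
The \emph{tracial baby Fock model} $\Gamma_\varepsilon$ of \cite{Bia} is the universal algebra generated by self-adjoint unitaries $\gamma_1,\ldots,\gamma_n$ with $\gamma_i\gamma_j=\varepsilon_{ij}\gamma_j\gamma_i$ for $i\ne j$.
The ordered products $\gamma_S$, $S\subseteq\{1,\ldots,n\}$, form an orthonormal basis for the trace given by $\nu(\gamma_S)=\delta_{S,\emptyset}$.
If all $\varepsilon_{ij}=1$, then $\Gamma_\varepsilon=L^\infty(\{\pm1\}^n)$ and the $\gamma_i$ are the Rademacher variables.

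The \emph{thermal baby Fock model} of \cite{Nou,LR} has generators $c_1,\ldots,c_n$ with
\begin{equation}\label{eq:thermalrel}
 c_k^2=0,\quad c_k^*c_k+c_kc_k^*=1,\quad
 c_kc_l=\varepsilon_{kl}c_lc_k,\quad c_k^*c_l=\varepsilon_{kl}c_lc_k^*\quad(k\ne l).
\end{equation}
The universal algebra for these relations is $M_{2^n}(\CC)$.
Given $a_1,\ldots,a_n\in(0,1)$, let $\omega$ be the state with density proportional to $\prod_k(a_k/(1-a_k))^{c_k^*c_k}$.
The commuting projections $c_k^*c_k$ are independent under $\omega$, with means $a_k$.
The state is invariant under the gauge automorphisms $c_k\mapsto\lambda_kc_k$, $|\lambda_k|=1$.
Its modular group multiplies $c_k$ by $(a_k/(1-a_k))^{-it}$.
If all $\varepsilon_{kl}=-1$, this is the CAR algebra with a quasi-free state.

Let $-1<q<1$, and let $(U_t)$ be a strongly continuous orthogonal group on a real Hilbert space $\cH_\RR$.
The \emph{$q$-Araki--Woods algebra} $\Gamma_q=\Gamma_q(\cH_\RR,U_t)$ of \cite{Hia} acts on the $q$-Fock space over the associated one-particle space $\cH\supseteq\cH_\RR$.
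It is generated by the fields $s(\xi)=\ell(\xi)+\ell(\xi)^*$, $\xi\in\cH_\RR$, and its vacuum state is denoted by $\varphi$.
We need three standard facts.
\begin{enumerate}
\item For $f,g\in\cH$, the operator $\ell(f)^*\ell(g)-q\ell(g)\ell(f)^*$ is a scalar.
For $f,g\in\cH_\RR$ this scalar is $\varphi(s(f)s(g))$.
\item If $f_1,\ldots,f_m\in\cH$ are orthonormal, then $\|\sum_j\ell(f_j)\ell(f_j)^*\|\le(1-|q|)^{-1}$.
This restates the inequality $P_{k+1}\le(1-|q|)^{-1}(1\otimes P_k)$ for the $q$-symmetrizers \cite{BS}.
\item A real isometry $V$ that intertwines two orthogonal groups induces a normal vacuum-preserving embedding with $s(\xi)\mapsto s(V\xi)$.
There is a normal vacuum-preserving conditional expectation onto its range \cite{Hia}.
\end{enumerate}

\begin{lemma}\label{lem:LLN}
Let $\xi,\eta\in\cH_\RR$, and let $e_1,\ldots,e_m$ be the standard basis of $\RR^m$.
In $\Gamma_q(\cH_\RR\otimes\RR^m,U_t\otimes1)$,
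\[
 \Bigl\|\frac1m\sum_{j=1}^ms(\xi\otimes e_j)s(\eta\otimes e_j)-\varphi(s(\xi)s(\eta))1\Bigr\|
 \le\frac{4\|\xi\|\|\eta\|}{(1-|q|)\sqrt m}.
\]
\end{lemma}
\begin{proof}
Put $u_j=\ell(\xi\otimes e_j)$ and $v_j=\ell(\eta\otimes e_j)$.
By (1),
\[
 s(\xi\otimes e_j)s(\eta\otimes e_j)-\varphi(s(\xi)s(\eta))1=u_jv_j+u_jv_j^*+qv_ju_j^*+(v_ju_j)^*.
\]
Apply $\|\sum A_jB_j\|\le\|\sum A_jA_j^*\|^{1/2}\|\sum B_j^*B_j\|^{1/2}$ to each of the four sums over $j$.
Estimate the first factor by (2) and the second by the triangle inequality.
Each sum then has norm at most $\sqrt m\,\|\xi\|\|\eta\|/(1-|q|)$.
\end{proof}

\section{The Sharp Khintchine Inequality for Rademacher Sums}

The proof has four steps.
First, we show that passing to the modulus does not increase the fluctuation at a single site.
Second, we sum this estimate over the sites of the baby Fock model.
Third, we turn the resulting $L^2$ inequality into a bound for lifts.
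Finally, we dualize and test the constant.

\subsection{The one-site inequality}
The first assertion below is the self-adjoint case of an inequality of Araki and Yamagami \cite{AY}.

\begin{lemma}\label{lem:onesite}
Let $\tau$ be a faithful normal finite trace on a von Neumann algebra $\cA$.
For self-adjoint $A,B\in\cA$,
\begin{equation}\label{eq:lipschitz}
 \bigl\||A|-|B|\bigr\|_2\le\|A-B\|_2.
\end{equation}
Consequently, if $\theta$ is a trace-preserving automorphism and $d=\frac12(\id-\theta)$, then
$\|d(|A|)\|_2\le\|d(A)\|_2$.
\end{lemma}
\begin{proof}
In terms of positive and negative parts,
\[
 \|A-B\|_2^2-\bigl\||A|-|B|\bigr\|_2^2=2\tau(|A||B|-AB)=4\tau(A_+B_-+A_-B_+)\ge0.
\]
For the second assertion, take $B=\theta(A)$ and use $|\theta(A)|=\theta(|A|)$.
\end{proof}

When $\theta$ is conjugation by $\operatorname{diag}(1,-1)$ on $2\times2$ block matrices, $d(A)$ is the off-diagonal part of $A$.
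Thus the modulus preserves the total $L^2$ norm and does not increase the $L^2$ norm of the off-diagonal blocks.

\subsection{Tensorization on the baby Fock model}
For a tracial algebra $(\cM,\tau)$ and $y\in\cM^n$, write $\|y\|_2^2=\sum_i\|y_i\|_2^2$.

\begin{proposition}\label{prop:modulus}
Let $(\cM,\tau)$ be a tracial algebra, let $y\in\cM^n$, and put $X=\sum_iy_i\otimes\gamma_i\in\cM\otimes\Gamma_\varepsilon$.
For every choice of the signs $\varepsilon_{ij}$,
\begin{equation}\label{eq:modulus}
 \|y\|_2^2\le\bigl\|\bE|X|\bigr\|_2^2+\bigl\|\bE|X^*|\bigr\|_2^2 .
\end{equation}
\end{proposition}
\begin{proof}
Give $M_2(\cM)$ the trace $\operatorname{Tr}\otimes\tau$, where $\operatorname{Tr}$ is unnormalized, and put
\begin{equation}\label{eq:dilation}
 \widetilde X=\begin{pmatrix}0&X\\X^*&0\end{pmatrix},\qquad
 G=|\widetilde X|=\begin{pmatrix}|X^*|&0\\0&|X|\end{pmatrix}.
\end{equation}
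Then $\|G\|_2^2=\|\widetilde X\|_2^2=2\|y\|_2^2$.
Expand $G=\sum_SG_S\otimes\gamma_S$ with $G_S\in M_2(\cM)$.

Let $\theta_i$ be the automorphism that changes the sign of $\gamma_i$ and fixes both the other generators and the coefficients.
It exists and preserves the trace for every choice of signs.
The map $d_i=\frac12(\id-\theta_i)$ is the orthogonal projection onto the words that contain $\gamma_i$.
Since $\widetilde X$ has degree one, Lemma~\ref{lem:onesite} gives
\[
 \sum_S|S|\,\|G_S\|_2^2=\sum_i\|d_iG\|_2^2\le\sum_i\|d_i\widetilde X\|_2^2=\|\widetilde X\|_2^2=\|G\|_2^2.
\]
The product $\theta_1\cdots\theta_n$ sends $\widetilde X$ to $-\widetilde X$, so it fixes $G$.
Hence $G_S=0$ whenever $|S|$ is odd, and the left side is at least $2(\|G\|_2^2-\|G_\emptyset\|_2^2)$.
It follows that $\|G_\emptyset\|_2^2\ge\frac12\|G\|_2^2=\|y\|_2^2$.
As $G_\emptyset=\operatorname{diag}(\bE|X^*|,\bE|X|)$, this is \eqref{eq:modulus}.
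\end{proof}

\subsection{From the modulus inequality to lifts}
The next proposition applies to any orthonormal system $\xi_1,\ldots,\xi_n$ in a tracial algebra $(\cN,\nu)$.

\begin{proposition}\label{prop:nearest}
Let $(\cM,\tau)$ be a tracial algebra and let $C>0$.
Suppose that for every $y\in\cM^n$, the element $X=\sum_iy_i\otimes\xi_i$ satisfies
\begin{equation}\label{eq:hyp}
 2\|y\|_2^2\le C^2\Bigl(\bigl\|\bE|X|\bigr\|_2^2+\bigl\|\bE|X^*|\bigr\|_2^2\Bigr).
\end{equation}
Then every $z\in\cM^n$ has a lift of norm at most $C\|z\|_{\rc}$.
\end{proposition}
\begin{proof}
We may assume that $\|z\|_{\rc}\le1$.
The set
\[
 K=\{\widehat F:F\in\cM\ot\cN,\ \|F\|\le C\}
\]
is convex and weakly compact in the Hilbert space $L^2(\cM)^n$.
Let $w=\widehat F$, with $\|F\|\le C$, be the point of $K$ nearest to $z$.
Put $y=z-w\in\cM^n$ and $X=\sum_iy_i\otimes\xi_i$.
We must show that $y=0$.

By the choice of $w$, the functional $w'\mapsto\re\sum_i\tau(y_i^*w_i')$ attains its maximum over $K$ at $w$.
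For $w'=\widehat{F'}$, its value is $\re(\tau\otimes\nu)(X^*F')$.
Therefore
\[
 \re(\tau\otimes\nu)(X^*F)=C\|X\|_1 .
\]
Lemma~\ref{lem:norming}, applied to $U=F/C$, upgrades this scalar equality to the operator identities
\[
 X^*F=C|X|,\qquad FX^*=C|X^*|.
\]
By \eqref{eq:coeff}, $\bE(X^*F)=\sum_iy_i^*w_i$ and $\bE(FX^*)=\sum_iw_iy_i^*$.
Substituting $w=z-y$, we obtain
\begin{equation}\label{eq:identity}
 \sum_iy_i^*z_i=C\,\bE|X|+\sum_iy_i^*y_i,\qquad
 \sum_iz_iy_i^*=C\,\bE|X^*|+\sum_iy_iy_i^* .
\end{equation}

We now compare the $L^2$ norms of the two sides.
Each left side is a row times a column, so
\[
 \Bigl\|\sum_iy_i^*z_i\Bigr\|_2\le\|y\|_2\Bigl\|\sum_iz_i^*z_i\Bigr\|^{1/2}\le\|y\|_2,\qquad
 \Bigl\|\sum_iz_iy_i^*\Bigr\|_2\le\Bigl\|\sum_iz_iz_i^*\Bigr\|^{1/2}\|y\|_2\le\|y\|_2.
\]
Each right side is a sum of two positive operators, and $\|P+Q\|_2^2\ge\|P\|_2^2+\|Q\|_2^2$ for $P,Q\ge0$.
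Adding the two resulting inequalities and using \eqref{eq:hyp} gives
\begin{align*}
 2\|y\|_2^2&\ge C^2\Bigl(\bigl\|\bE|X|\bigr\|_2^2+\bigl\|\bE|X^*|\bigr\|_2^2\Bigr)+\Bigl\|\sum_iy_i^*y_i\Bigr\|_2^2\\
 &\ge2\|y\|_2^2+\Bigl\|\sum_iy_i^*y_i\Bigr\|_2^2 .
\end{align*}
Thus $\sum_iy_i^*y_i=0$, and $F$ is a lift of $z$.
\end{proof}

\subsection{The sharp constant}

\begin{theorem}[Sharp Khintchine inequality]\label{thm:main}
Let $\cM$ be a von Neumann algebra, and let $\Gamma_\varepsilon$ be a tracial baby Fock model with $n$ generators and arbitrary signs.
Every $z\in\cM^n$ has a lift $F\in\cM\otimes\Gamma_\varepsilon$ with $\|F\|\le\sqrt2\,\|z\|_{\rc}$, and
\begin{equation}\label{eq:main}
 \frac1{\sqrt2}\tn{x}\le\Bigl\|\sum_ix_i\otimes\gamma_i\Bigr\|_1\le\tn{x},\qquad x\in L^1(\cM)^n.
\end{equation}
For every $n\ge2$ and every choice of signs, $\sqrt2$ is the best constant valid for all $\cM$.
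In particular, the best constant in \eqref{eq:intro} is $C=\sqrt2$.
\end{theorem}
\begin{proof}
Proposition~\ref{prop:modulus} is \eqref{eq:hyp} with $C=\sqrt2$.
Proposition~\ref{prop:nearest} and Lemma~\ref{lem:reduction} give the lifts and \eqref{eq:main}.

For optimality, take $\cM=\Gamma_\varepsilon$ with its trace, $x_i=\gamma_i/\sqrt2$ for $i=1,2$, and $x_i=0$ otherwise.
Choosing $z=x$ in \eqref{eq:duality} shows that $\tn{x}\ge1$.
The symmetries $\gamma_1\otimes\gamma_1$ and $\gamma_2\otimes\gamma_2$ commute and are distributed as two independent signs.
Hence $\|\sum_ix_i\otimes\gamma_i\|_1=1/\sqrt2$.
\end{proof}

\begin{remark}
Compressing $X$ to the scalar function $\epsilon\mapsto\|X(\epsilon)\|_1$ leads to the moment comparison of \cite{LO}, in which $\tn{\cdot}$ does not appear.
The modulus keeps the operators $\bE|X|$ and $\bE|X^*|$, and these are exactly the terms that occur in \eqref{eq:identity}.
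\end{remark}

\section{Thermal Baby Fock Models and \texorpdfstring{$q$}{q}-Araki--Woods Algebras}

We now leave the tracial setting.
As in Speicher's central limit theorem \cite{Spe}, each mode is split into $m$ copies and $m$ tends to infinity.
The row and column sums over the copies then concentrate near their means, which allows us to apply Theorem~\ref{thm:main}.

For a von Neumann algebra $\cB$ with a normal state $\psi$, write $\bE_\psi=\id\otimes\psi$.
For $Y\in\cM\ot\cB$, put
\[
 \|Y\|_{\rc,\psi}=\max\bigl\{\|\bE_\psi(Y^*Y)\|^{1/2},\|\bE_\psi(YY^*)\|^{1/2}\bigr\}.
\]

\begin{lemma}\label{lem:transfer}
Let $J$ be a finite set, and let $(\theta_\epsilon)$ be a $\psi$-preserving action of the group $\{\pm1\}^J$ on $\cB$.
Let $Y_j\in\cM\ot\cB$ for $j\in J$.
There is $G\in\cM\ot\cB$ with $\|G\|\le\sqrt2\,\|(Y_j)_j\|_{\rc}$ such that
\[
 \bE_\psi\bigl((1\otimes b)G\bigr)=\bE_\psi\bigl((1\otimes b)Y_j\bigr)
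\]
whenever $j\in J$ and $b\in\cB$ satisfy $\theta_\epsilon(b)=\epsilon_jb$ for all $\epsilon$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:main} to the Rademacher variables, with coefficient algebra $\cM\ot\cB$.
It gives a function $F:\{\pm1\}^J\to\cM\ot\cB$, bounded by $\sqrt2\,\|(Y_j)_j\|_{\rc}$, with $\Ave_\epsilon\epsilon_jF(\epsilon)=Y_j$.
Put $G=\Ave_\epsilon(\id\otimes\theta_\epsilon)(F(\epsilon))$.
Since $\psi$ is invariant,
\[
 \bE_\psi\bigl((1\otimes b)(\id\otimes\theta_\epsilon)(F(\epsilon))\bigr)=\epsilon_j\bE_\psi\bigl((1\otimes b)F(\epsilon)\bigr).
\]
Average over $\epsilon$.
\end{proof}

\subsection{Thermal baby Fock models}
Let $(\Gamma,\omega)$ be the model \eqref{eq:thermalrel}, and let
\[
 Y=\sum_{k=1}^n\bigl(z_k\otimes c_k+z_k'\otimes c_k^*\bigr),\qquad z_k,z_k'\in\cM.
\]
By gauge invariance,
\[
 \bE_\omega(Y^*Y)=\sum_k\bigl(a_kz_k^*z_k+(1-a_k)z_k'^*z_k'\bigr),\qquad
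 \bE_\omega(YY^*)=\sum_k\bigl((1-a_k)z_kz_k^*+a_kz_k'z_k'^*\bigr).
\]
The CAR theorem of \cite{HM} concerns only one of the two families $(c_k)$ and $(c_k^*)$.

\begin{theorem}\label{thm:thermal}
For all signs $\varepsilon_{kl}$ and all $a_k\in(0,1)$, there is $F\in\cM\otimes\Gamma$ with $\|F\|\le\sqrt2\,\|Y\|_{\rc,\omega}$ such that
\begin{equation}\label{eq:thermal}
 \bE_\omega\bigl((1\otimes b)F\bigr)=\bE_\omega\bigl((1\otimes b)Y\bigr),\qquad b\in\{c_k,c_k^*:1\le k\le n\}.
\end{equation}
The constant $\sqrt2$ is optimal for this class of models.
\end{theorem}
\begin{proof}
Assume that $\|Y\|_{\rc,\omega}=1$.
We use the $m$-fold version of the doubling in \cite[Section 5]{Wu}.
Let $(\widehat\Gamma,\widehat\omega)$ be the thermal model with generators $c_{kj}$, where $1\le k\le n$ and $1\le j\le m$.
Two copies of the same mode have sign $-1$, copies of modes $k\ne l$ have sign $\varepsilon_{kl}$, and $c_{kj}$ has parameter $a_k$.

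The elements $m^{-1/2}\sum_jc_{kj}$ satisfy \eqref{eq:thermalrel}, so they define a unital embedding $\iota:\Gamma\to\widehat\Gamma$.
This embedding intertwines the modular groups.
A matrix algebra has only one KMS state for a given automorphism group, so $\widehat\omega\circ\iota=\omega$.
By Takesaki's theorem \cite{Tak}, there is an $\widehat\omega$-preserving conditional expectation onto $\iota(\Gamma)$.
Let $P:\widehat\Gamma\to\Gamma$ be its composition with $\iota^{-1}$.

Put $N_k=\sum_jc_{kj}^*c_{kj}$.
Let $p$ be the joint spectral projection on which $|N_k/m-a_k|\le m^{-1/3}$ for every $k$, and define
\[
 Y_{kj}=m^{-1/2}\bigl(z_k\otimes pc_{kj}p+z_k'\otimes pc_{kj}^*p\bigr).
\]
Since $p\le1$ and $c_{kj}^2=0$,
\[
 \sum_{k,j}Y_{kj}^*Y_{kj}\le\sum_k\Bigl(z_k^*z_k\otimes p\frac{N_k}m+z_k'^*z_k'\otimes p\Bigl(1-\frac{N_k}m\Bigr)\Bigr)
 \le1+m^{-1/3}\sum_k\bigl(\|z_k\|^2+\|z_k'\|^2\bigr).
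\]
The same bound holds for $\sum_{k,j}Y_{kj}Y_{kj}^*$.
Apply Lemma~\ref{lem:transfer} to the automorphisms $c_{kj}\mapsto\epsilon_{kj}c_{kj}$.
Let $G$ be the resulting element, and put $F_m=(\id\otimes P)(G)$.
Then $\limsup_m\|F_m\|\le\sqrt2$, and
\begin{align*}
 \bE_\omega\bigl((1\otimes c_k^*)F_m\bigr)
 &=m^{-1/2}\sum_j\bE_{\widehat\omega}\bigl((1\otimes c_{kj}^*)G\bigr)\\
 &=m^{-1/2}\sum_j\bE_{\widehat\omega}\bigl((1\otimes c_{kj}^*)Y_{kj}\bigr)
 =\frac1m\sum_j\widehat\omega(c_{kj}^*pc_{kj}p)\,z_k .
\end{align*}
The terms containing $z_k'$ vanish by gauge invariance.

We have $c_{kj}^*pc_{kj}=c_{kj}^*c_{kj}p'$, where $p'$ is defined like $p$ with $N_k-1$ in place of $N_k$.
Chebyshev's inequality shows that $\widehat\omega(p)$ and $\widehat\omega(p')$ tend to $1$.
The displayed expression therefore tends to $a_kz_k=\bE_\omega((1\otimes c_k^*)Y)$.
The same computation, with $N_k+1$ in place of $N_k-1$, gives $\bE_\omega((1\otimes c_k)F_m)\to(1-a_k)z_k'$.
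Any weak-$^*$ cluster point of $(F_m)$ has the required properties.

For optimality, take $n=1$, $a_1=\frac12$, $\cM=\CC$ and $Y=\sqrt2\,c_1$.
Then $\|Y\|_{\rc,\omega}=1$, while \eqref{eq:thermal} forces an off-diagonal entry of the $2\times2$ matrix $F$ to equal $\sqrt2$.
\end{proof}

\subsection{\texorpdfstring{$q$}{q}-Araki--Woods algebras}
No boundedness or almost periodicity of the generator of $(U_t)$ is needed here.

\begin{theorem}\label{thm:AW}
Let $-1<q<1$, and let $Y=\sum_{i=1}^nz_i\otimes s(\xi_i)$ with $z_i\in\cM$ and $\xi_i\in\cH_\RR$.
There is $F\in\cM\ot\Gamma_q$ with $\|F\|\le\sqrt2\,\|Y\|_{\rc,\varphi}$ such that
\begin{equation}\label{eq:AW}
 \bE_\varphi\bigl((1\otimes s(\eta))F\bigr)=\bE_\varphi\bigl((1\otimes s(\eta))Y\bigr),\qquad\eta\in\cH_\RR.
\end{equation}
No smaller constant is valid for all $q$.
\end{theorem}
\begin{proof}
Let $(\widehat\Gamma,\widehat\varphi)$ be the $q$-Araki--Woods algebra of $(\cH_\RR\otimes\RR^m,U_t\otimes1)$.
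By fact (3) of Section~\ref{sec:models}, there is an embedding $\iota:\Gamma_q\to\widehat\Gamma$ with
\[
 \iota(s(\xi))=m^{-1/2}\sum_js(\xi\otimes e_j).
\]
Let $P$ be the vacuum-preserving conditional expectation onto its range, composed with $\iota^{-1}$.
The same fact gives vacuum-preserving automorphisms with $\theta_\epsilon(s(\xi\otimes e_j))=\epsilon_js(\xi\otimes e_j)$.

Put $Y_j=m^{-1/2}\sum_iz_i\otimes s(\xi_i\otimes e_j)$.
Lemma~\ref{lem:LLN} shows that, as $m\to\infty$,
\[
 \Bigl\|\sum_jY_j^*Y_j-\bE_\varphi(Y^*Y)\otimes1\Bigr\|\to0,\qquad
 \Bigl\|\sum_jY_jY_j^*-\bE_\varphi(YY^*)\otimes1\Bigr\|\to0.
\]
Take $G$ from Lemma~\ref{lem:transfer}, and put $F_m=(\id\otimes P)(G)$.
Then $\limsup_m\|F_m\|\le\sqrt2\,\|Y\|_{\rc,\varphi}$.
For every $m$ and every $\eta\in\cH_\RR$,
\[
 \bE_\varphi\bigl((1\otimes s(\eta))F_m\bigr)
 =m^{-1/2}\sum_j\bE_{\widehat\varphi}\bigl((1\otimes s(\eta\otimes e_j))Y_j\bigr)
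 =\sum_i\varphi(s(\eta)s(\xi_i))\,z_i .
\]
This is \eqref{eq:AW} for $F_m$, and a weak-$^*$ cluster point completes the construction.

For optimality, take $U_t=1$, orthonormal vectors $\xi_1,\xi_2$, and $\cM=M_2(\CC)$ with its normalized trace $\tau$.
Let $z_i=\sigma_i/\sqrt2$ for two anticommuting Pauli matrices $\sigma_1,\sigma_2$.
Then $Y=Y^*$ and $\|Y\|_{\rc,\varphi}=1$.
Any $F$ satisfying \eqref{eq:AW} obeys
\[
 1=(\tau\otimes\varphi)(Y^2)=(\tau\otimes\varphi)(YF)\le\|F\|\,\|Y\|_1 .
\]
By the $q$-Wick formula, the moments of $Y$ are polynomials in $q$.
As $q\downarrow-1$, they converge to the moments obtained when $s(\xi_1)$ and $s(\xi_2)$ are anticommuting symmetries.
The limiting law is $\frac12\delta_0+\frac14\delta_{\sqrt2}+\frac14\delta_{-\sqrt2}$, so $\|Y\|_1\to1/\sqrt2$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:AW} is a Khintchine inequality in the predual.
Let $\Lambda$ be a normal functional on $\cM\ot\Gamma_q$ of the form
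$\Lambda(F)=\sum_i\tr\bigl(x_i\,\bE_\varphi((1\otimes s(\eta_i))F)\bigr)$, with $x_i\in L^1(\cM)$.
Then $|\Lambda(Y)|\le\sqrt2\,\|\Lambda\|\,\|Y\|_{\rc,\varphi}$ for every $Y$ as in the theorem.
Theorem~\ref{thm:thermal} can be read in the same way.
\end{remark}

\section{Spheres and Gaussian Variables}

Proposition~\ref{prop:nearest} also detects the dependence on the number of variables.
Let $\KK=\RR$ or $\CC$, and let $\mathbb S$ be the unit sphere of $\KK^n$ with its uniform probability measure $\sigma$.
The functions $\xi_i(v)=\sqrt n\,v_i$ are orthonormal in $L^2(\mathbb S)$.

\begin{theorem}\label{thm:sphere}
Put $C_n=\sqrt{2n/(n+1)}$, and let $\cM$ be a von Neumann algebra.
Every $z\in\cM^n$ has a lift in $\cM\ot L^\infty(\mathbb S)$ of norm at most $C_n\|z\|_{\rc}$, and
\[
 \tn{x}\le C_n\int_{\mathbb S}\Bigl\|\sqrt n\sum_iv_ix_i\Bigr\|_1\,d\sigma(v),\qquad x\in L^1(\cM)^n.
\]
The constant is optimal for every odd $n$.
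\end{theorem}
\begin{proof}
We verify \eqref{eq:hyp} with $C=C_n$ for a tracial algebra $\cM$.
For $n=1$ the moduli are constant, and \eqref{eq:hyp} is an equality.
Let $n\ge2$, $\kappa=\dim_\RR\KK$ and $d=\kappa n$.
Put $X(v)=\sqrt n\sum_iv_iy_i$, and define $\widetilde X(v)$ and $G(v)$ as in \eqref{eq:dilation}.
The map $v\mapsto\widetilde X(v)$ is real-linear on $\KK^n=\RR^d$, and
\[
 \int_{\mathbb S}\|G\|_2^2\,d\sigma=\int_{\mathbb S}\|\widetilde X\|_2^2\,d\sigma=2\|y\|_2^2 .
\]
Hence $\sum_e\|\widetilde X(e)\|_2^2=2d\|y\|_2^2$ for every real orthonormal basis $(e)$ of $\RR^d$.

By \eqref{eq:lipschitz}, $G$ is a Lipschitz function with values in a Hilbert space.
It is therefore differentiable almost everywhere and belongs to the Sobolev space $H^1$.
The same inequality gives $\|\partial_eG(v)\|_2\le\|\widetilde X(e)\|_2$ for every tangent vector $e$ at $v$.
If $\KK=\CC$, then $G(e^{it}v)=G(v)$, so $\partial_{iv}G(v)=0$; also $\|\widetilde X(iv)\|_2=\|\widetilde X(v)\|_2$.
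Choose an orthonormal basis that contains $v$, and also $iv$ in the complex case.
We find
\[
 \|\nabla G(v)\|^2\le2d\|y\|_2^2-\kappa\|\widetilde X(v)\|_2^2,
 \qquad\text{so}\qquad
 \int_{\mathbb S}\|\nabla G\|^2\,d\sigma\le2(d-\kappa)\|y\|_2^2 .
\]
The Laplacian has eigenvalue $k(k+d-2)$ on spherical harmonics of degree $k$.
Since $G$ is even, its nonconstant part lies in eigenspaces with eigenvalue at least $2d$.
Consequently,
\[
 \bigl\|\bE|X|\bigr\|_2^2+\bigl\|\bE|X^*|\bigr\|_2^2=\Bigl\|\int_{\mathbb S}G\,d\sigma\Bigr\|_2^2
 \ge2\|y\|_2^2\Bigl(1-\frac{d-\kappa}{2d}\Bigr)=\frac{n+1}{n}\|y\|_2^2 .
\]
This is \eqref{eq:hyp}, and Proposition~\ref{prop:nearest} and Lemma~\ref{lem:reduction} apply.

For optimality we use the exterior algebra example from \cite{HI,HM}.
Let $n=2k+1$, and let $A_i:\Lambda^k\CC^n\to\Lambda^{k+1}\CC^n$ be exterior multiplication by the $i$th basis vector.
Both spaces have dimension $\binom nk$, so we regard the $A_i$ as square matrices, with the normalized trace.
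They satisfy
\begin{equation}\label{eq:exterior}
 \sum_iA_i^*A_i=\sum_iA_iA_i^*=(k+1)1 .
\end{equation}
For every unit vector $v$, the matrix $\sum_iv_iA_i$ is a partial isometry of rank $\binom{n-1}k=\frac{k+1}n\binom nk$.
Thus $\|\sqrt n\sum_iv_iA_i\|_1=(k+1)/\sqrt n$.
Choosing $z_i=A_i/\sqrt{k+1}$ in \eqref{eq:duality} gives $\tn{A}\ge\sqrt{k+1}$.
The ratio is at least $\sqrt{n/(k+1)}=C_n$.
\end{proof}

\begin{corollary}\label{cor:gauss}
Let $g_1,\ldots,g_n$ be independent standard real Gaussian variables.
Let $K_n$ be the best constant such that $\tn{x}\le K_n\,\mathbf E\|\sum_ig_ix_i\|_1$ for all $\cM$ and all $x\in L^1(\cM)^n$.
Then
\[
 K_n\le\frac{n\,\Gamma(n/2)}{\sqrt{n+1}\;\Gamma((n+1)/2)},
\]
with equality for odd $n$.
The sequence $(K_n)$ is nondecreasing and converges to $\sqrt2$.
\end{corollary}
\begin{proof}
Write $(g_i)_i=Rv$, where $v$ is uniform on the real sphere and independent of $R\ge0$.
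Then $\mathbf ER=\sqrt2\,\Gamma((n+1)/2)/\Gamma(n/2)$, and $K_n$ is $\sqrt n/\mathbf ER$ times the best constant for the sphere.
Theorem~\ref{thm:sphere} gives the bound and the equality for odd $n$.
Adding a zero coefficient shows that $K_n\le K_{n+1}$.
Finally, $\mathbf ER/\sqrt n\to1$ and $C_n\to\sqrt2$.
\end{proof}

For example, $K_1=\sqrt{\pi/2}$ is the scalar constant, while $K_3=3\sqrt\pi/4$ is already larger.
For $\KK=\CC$, Theorem~\ref{thm:sphere} is a finite-$n$ form of the complex Gaussian theorem of \cite{HM}.

\section{Cotype and the Little Grothendieck Inequality}

Tomczak-Jaegermann \cite{TJ} proved that noncommutative $L^1$ spaces have cotype $2$, and the Rademacher estimate of \cite{HM} bounds the constant by $\sqrt3$.
Its exact value is the same as for $\ell^1$.

\begin{corollary}\label{cor:cotype}
For every von Neumann algebra $\cM$ and all $x_1,\ldots,x_n\in L^1(\cM)$,
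\[
 \Bigl(\sum_i\|x_i\|_1^2\Bigr)^{1/2}\le\sqrt2\Ave_\epsilon\Bigl\|\sum_i\epsilon_ix_i\Bigr\|_1 .
\]
If $\dim\cM\ge2$, the constant is optimal, even when the mean on the right is replaced by the quadratic mean.
\end{corollary}
\begin{proof}
Choose contractions $u_i$ with $\tr(u_i^*x_i)=\|x_i\|_1$.
If $t_i\ge0$ and $\sum_it_i^2=1$, then $\|(t_iu_i)_i\|_{\rc}\le1$.
By \eqref{eq:duality}, $(\sum_i\|x_i\|_1^2)^{1/2}\le\tn{x}$, and Theorem~\ref{thm:main} gives the inequality.
For optimality, take normal states $\psi_1,\psi_2$ with orthogonal supports, and put $x_1=\frac12(\psi_1+\psi_2)$ and $x_2=\frac12(\psi_1-\psi_2)$.
Then $x_1$, $x_2$ and $x_1\pm x_2$ all have norm one.
\end{proof}

The noncommutative little Grothendieck inequality is due to Pisier \cite{Pis78}.
For complex-linear maps, Haagerup \cite{Haa85} proved \eqref{eq:GT} below with the constant $2$, and Haagerup and Itoh \cite{HI} showed that this is optimal.
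For real-linear maps, such as maps on the self-adjoint part of a $C^*$-algebra, the Rademacher estimate of \cite{HM} gives the constant $3$.

\begin{corollary}\label{cor:GT}
Let $\cA$ be a $C^*$-algebra, let $H$ be a real Hilbert space, and let $u:\cA\to H$ be bounded and real-linear.
For every finite sequence $x=(x_j)$ in $\cA$,
\begin{equation}\label{eq:GT}
 \sum_j\|u(x_j)\|^2\le2\|u\|^2\|x\|_{\rc}^2 .
\end{equation}
If $\dim H=n<\infty$, the constant $2$ can be replaced by $2n/(n+1)$.
The latter constant is optimal for odd $n$, and $2$ is optimal in general, even for self-adjoint $x_j$.
\end{corollary}
\begin{proof}
After projecting onto the span of the $u(x_j)$, it suffices to treat $H=\RR^n$.
Replacing $x$ by its image under a real orthogonal matrix changes neither side of \eqref{eq:GT}.
We may thus arrange that $u(x_j)=0$ for $j>n$.
Discarding those terms, or adding zero terms, we may assume that $x\in\cA^n$.

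Let $F\in\cA^{**}\ot L^\infty(\mathbb S)$ be a lift of $x$ given by Theorem~\ref{thm:sphere} with $\KK=\RR$.
For $h\in\RR^n$, write $\langle u(\cdot),h\rangle=\re\psi_h$ with $\psi_h\in\cA^*$.
Then $h\mapsto\psi_h$ is real-linear and $\|\psi_h\|\le\|u\|\,|h|$.
Define $f\in L^\infty(\mathbb S;\RR^n)$ by $\langle f,h\rangle=\re(\psi_h\otimes\id)(F)$.
We have $|f|\le\|u\|\,\|F\|$ almost everywhere, and $\int\xi_jf\,d\sigma=u(x_j)$ because the $\xi_j$ are real.
Bessel's inequality gives
\[
 \sum_j\|u(x_j)\|^2\le\int_{\mathbb S}|f|^2\,d\sigma\le C_n^2\|u\|^2\|x\|_{\rc}^2 .
\]

For optimality, let $n=2k+1$ and take the matrices $A_i$ of \eqref{eq:exterior}.
Put
\[
 B_i=\begin{pmatrix}0&A_i\\A_i^*&0\end{pmatrix},\qquad
 u(x)=\bigl(\re\tau(xB_i)\bigr)_{i=1}^n,\qquad \rho=\frac{k+1}n,
\]
where $\tau$ is the normalized trace.
For every real unit vector $v$, the modulus of $\sum_iv_iB_i$ is a projection of trace $\rho$.
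Hence $\|u\|=\rho$ and $\tau(B_iB_j)=\rho\delta_{ij}$.
It follows that $\sum_j\|u(B_j)\|^2=n\rho^2$, while $\|B\|_{\rc}^2=k+1$.
The constant is therefore at least $n/(k+1)=2n/(n+1)$, which tends to $2$.
\end{proof}

\begin{remark}
It is natural to ask whether the scalar Khintchine constants of \cite{Haa81} remain valid with operator coefficients for $1<p<2$.
Our argument does not answer this question.
The estimate following \eqref{eq:identity} uses that the dual tuple $z$ is bounded in operator norm, and this is special to $p=1$.
\end{remark}

\section*{Declaration of generative AI use}

The arguments and the text of this manuscript were produced by an AI system.

\begin{thebibliography}{99}

\bibitem{AY} H. Araki and S. Yamagami, An inequality for Hilbert--Schmidt norm, \emph{Comm. Math. Phys.} 81 (1981), 89--96.

\bibitem{Bia} P. Biane, Free hypercontractivity, \emph{Comm. Math. Phys.} 184 (1997), 457--474.

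\bibitem{BS} M. Bo\.zejko and R. Speicher, Completely positive maps on Coxeter groups, deformed commutation relations, and operator spaces, \emph{Math. Ann.} 300 (1994), 97--120.

\bibitem{Buc} A. Buchholz, Operator Khintchine inequality in non-commutative probability, \emph{Math. Ann.} 319 (2001), 1--16.

\bibitem{Gro} L. Gross, Hypercontractivity and logarithmic Sobolev inequalities for the Clifford--Dirichlet form, \emph{Duke Math. J.} 42 (1975), 383--396.

\bibitem{Haa81} U. Haagerup, The best constants in the Khintchine inequality, \emph{Studia Math.} 70 (1981), 231--283.

\bibitem{Haa85} U. Haagerup, The Grothendieck inequality for bilinear forms on $C^*$-algebras, \emph{Adv. Math.} 56 (1985), 93--116.

\bibitem{HI} U. Haagerup and T. Itoh, Grothendieck type norms for bilinear forms on $C^*$-algebras, \emph{J. Operator Theory} 34 (1995), 263--283.

\bibitem{HJX} U. Haagerup, M. Junge, and Q. Xu, A reduction method for noncommutative $L_p$-spaces and applications, \emph{Trans. Amer. Math. Soc.} 362 (2010), 2125--2165.

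\bibitem{HM} U. Haagerup and M. Musat, On the best constants in noncommutative Khintchine-type inequalities, \emph{J. Funct. Anal.} 250 (2007), 588--624.

\bibitem{Hia} F. Hiai, $q$-deformed Araki--Woods algebras, in \emph{Operator Algebras and Mathematical Physics (Constan\c ta, 2001)}, Theta, Bucharest, 2003, 169--202.

\bibitem{Jun} M. Junge, Operator spaces and Araki--Woods factors: a quantum probabilistic approach, \emph{Int. Math. Res. Pap.} (2006), Art. ID 76978.

\bibitem{King} C. King, Inequalities for trace norms of $2\times2$ block matrices, \emph{Comm. Math. Phys.} 242 (2003), 531--545.

\bibitem{KLO} S. Kwapie\'n, R. Lata{\l}a, and K. Oleszkiewicz, Comparison of moments of sums of independent random variables and differential inequalities, \emph{J. Funct. Anal.} 136 (1996), 258--268.

\bibitem{LO} R. Lata{\l}a and K. Oleszkiewicz, On the best constant in the Khinchin--Kahane inequality, \emph{Studia Math.} 109 (1994), 101--104.

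\bibitem{LR} H. H. Lee and \'E. Ricard, Hypercontractivity on the $q$-Araki--Woods algebras, \emph{Comm. Math. Phys.} 305 (2011), 533--553.

\bibitem{LP} F. Lust-Piquard, In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 303 (1986), 289--292.

\bibitem{LPP} F. Lust-Piquard and G. Pisier, Non commutative Khintchine and Paley inequalities, \emph{Ark. Mat.} 29 (1991), 241--260.

\bibitem{Nou} A. Nou, Asymptotic matricial models and QWEP property for $q$-Araki--Woods algebras, \emph{J. Funct. Anal.} 232 (2006), 295--327.

\bibitem{Pis78} G. Pisier, Grothendieck's theorem for noncommutative $C^*$-algebras, with an appendix on Grothendieck's constants, \emph{J. Funct. Anal.} 29 (1978), 397--415.

\bibitem{Pis12} G. Pisier, Grothendieck's theorem, past and present, \emph{Bull. Amer. Math. Soc.} 49 (2012), 237--323.

\bibitem{PR} G. Pisier and \'E. Ricard, The non-commutative Khintchine inequalities for $0<p<1$, \emph{J. Inst. Math. Jussieu} 16 (2017), 1103--1123.

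\bibitem{PX} G. Pisier and Q. Xu, Non-commutative $L^p$-spaces, in \emph{Handbook of the Geometry of Banach Spaces}, Vol. 2, North-Holland, Amsterdam, 2003, 1459--1517.

\bibitem{Spe} R. Speicher, A non-commutative central limit theorem, \emph{Math. Z.} 209 (1992), 55--66.

\bibitem{Sza} S. J. Szarek, On the best constants in the Khinchin inequality, \emph{Studia Math.} 58 (1976), 197--208.

\bibitem{Tak} M. Takesaki, Conditional expectations in von Neumann algebras, \emph{J. Funct. Anal.} 9 (1972), 306--321.

\bibitem{TJ} N. Tomczak-Jaegermann, The moduli of smoothness and convexity and the Rademacher averages of the trace classes $S_p$ $(1\le p<\infty)$, \emph{Studia Math.} 50 (1974), 163--182.

\bibitem{Wu} J. Wu, Sharp logarithmic Sobolev inequalities for $q$-Araki--Woods Ornstein--Uhlenbeck semigroups, arXiv:2610.33686, 2026.

\end{thebibliography}
\end{document}
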